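\documentclass[12pt]{amsart}
\usepackage[text={6.6in,9.1in},centering]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Sol}{\mathcal{S}}
\DeclareMathOperator{\tr}{tr}

\title[Singular continuous spectrum of palindromic models]{Singular continuous spectrum of the Thue--Morse and other palindromic Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Singular continuous spectrum, substitution, palindrome, Thue--Morse sequence, Laplacian.}
\subjclass[2020]{47B36, 37B10, 81Q10}

\begin{document}

\begin{abstract}
We prove that the Thue--Morse Hamiltonian has purely singular continuous spectrum for every element of its hull and every nonzero coupling. For an arbitrary primitive substitution whose language contains infinitely many palindromes, we prove that eigenvalues are almost surely absent. Hof, Knill and Simon proved this in 1995 for generic elements of the hull. Our almost sure result also covers all two-interval codings of irrational rotations, and for Arnoux--Rauzy and simple Toeplitz subshifts we exclude eigenvalues outside finitely many orbits. The same statements hold for the Laplacians of the corresponding random walks. The main tool is a quadratic identity for solutions, which requires neither periodic repetitions nor bounds on transfer matrices.
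\end{abstract}

\maketitle

\section{Introduction}

Singular continuous spectrum is the characteristic feature of the best understood self-similar operators in one dimension, such as the Fibonacci Hamiltonian. Chen and Teplyaev \cite{CT} established it for the Laplacian of a self-similar random walk on the half-line, and proposed their example as a guide to Fibonacci-type and other weakly self-similar models. In this paper we study such models on the whole line. Here one deals with a family of operators indexed by the sequences $\omega$ of a subshift. Absolutely continuous spectrum is ruled out by general theorems \cite{Kot,Rem}, so the problem is to rule out eigenvalues. One may try to do so for generic $\omega$, for almost every $\omega$, or for every $\omega$.

Two methods are available; see the survey \cite{D07}. The first goes back to Gordon \cite{Gor}. It needs a block repeated three times in a row, or a block repeated twice together with a bound on the trace of its transfer matrix. It excludes eigenvalues for every $\omega$ in the Sturmian \cite{DKL} and period doubling \cite{D01} subshifts, and for almost every $\omega$ in subshifts with enough cubes. The second method uses palindromes, and is due to Jitomirskaya and Simon \cite{JS} and to Hof, Knill and Simon \cite{HKS}. It applies to every strictly ergodic subshift with infinitely many palindromes, but it needs palindromes that are exponentially long compared with the distance from their centers to the origin. For an aperiodic primitive substitution, the sequences with this property form a null set \cite{DZ}, and the method gives only a generic result.

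The best known model caught between the two methods is the Thue--Morse Hamiltonian, studied since \cite{Bel,DPey}. Its potential contains no cubes, and at a dense set of energies in the spectrum its trace orbits are unbounded and its transfer matrices grow like $e^{c\sqrt n}$ \cite{LQY}. Eigenvalues were excluded for the reflection symmetric sequence and for generic $\omega$ \cite{DPey,HKS,DGR}. To our knowledge, the spectral type was not known on any set of positive measure.

We show that the Thue--Morse Hamiltonian has no eigenvalues for any $\omega$, and that palindromes suffice for an almost sure result for all primitive substitutions and many other subshifts. The starting point, as in \cite{JS,HKS}, is the Wronskian of a solution and its mirror image. The new step is to use a second occurrence of the central part of the palindrome. If that occurrence is shifted by $d$, and $x\mapsto x^*$ is the reflection, then each coordinate $y$ of a solution satisfies
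\begin{equation}\label{eq:main}
y(x)^2-y(x+d)\,y(x-d)=y(x^*)^2-y(x^*+d)\,y(x^*-d).
\end{equation}
Neither the energy nor the potential appears here. Thus a solution which is large at $x$ must be comparably large at one of five other points, however fast the transfer matrices grow.

\section{Main Results}\label{sec:main}

Let $\A$ be a finite alphabet, and let $\Omega\subset\A^{\Z}$ be a subshift, that is, a closed shift-invariant set. The finite words that occur in its elements are called words of $\Omega$. Given $V:\A\to\mathbb R$ and $c:\A\to(0,\infty)$, we associate with $\omega\in\Omega$ the operators
\begin{align*}
(H_\omega u)(n)&=u(n+1)+u(n-1)+V(\omega_n)u(n),\\
(\Delta_\omega f)(n)&=f(n)-\frac{c(\omega_{n-1})f(n-1)+c(\omega_n)f(n+1)}{c(\omega_{n-1})+c(\omega_n)}.
\end{align*}
The first acts on $\ell^2(\Z)$. The second generates the random walk with conductances $c(\omega_n)$, and is self-adjoint with respect to the weight $c(\omega_{n-1})+c(\omega_n)$.

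We treat both at once. Call $M:\A\to SL(2,\C)$ \emph{reversible} if each matrix $M(a)$ has equal diagonal entries. A \emph{solution} is a sequence $v:\Z\to\C^2$ with
\begin{equation}\label{eq:cocycle}
v(n+1)=M(\omega_n)\,v(n),\qquad n\in\Z.
\end{equation}
At every energy, the eigenvalue equations of $H_\omega$ and $\Delta_\omega$ take this form with a reversible $M$, and eigenfunctions give nonzero square summable solutions (Appendix~\ref{app}).

We say that $\Omega$ is \emph{uniformly palindromic} if there is an integer $C$ such that, for every $n\ge1$,
\begin{enumerate}
\item[(L)] there are at most $Cn$ words of $\Omega$ of length $n$;
\item[(P)] every word of $\Omega$ of length $Cn$ contains a palindrome of length at least $n$.
\end{enumerate}

\begin{theorem}\label{thm:ae}
Let $\Omega$ be uniformly palindromic. There exist $\gamma>0$, depending only on $C$, and a Borel set $\Omega_0\subset\Omega$, of full measure for every invariant probability measure, with the following property. For $\omega\in\Omega_0$, every reversible $M$ and every solution $v$,
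\[
\sum_{|n|\le L}|v(n)|^2\ \ge\ L^{\gamma}\,|v(0)|^2\qquad\text{for all } L\ge L_0(\omega).
\]
In particular, if $\omega\in\Omega_0$, then $H_\omega$ and $\Delta_\omega$ have no eigenvalues for any choice of $V$ and $c$.
\end{theorem}

A subshift is \emph{linearly repetitive} if, for some $C$, each of its words of length $n$ occurs in each of its words of length $Cn$. It is \emph{rich} if each of its words $w$ contains $|w|$ distinct nonempty palindromes, which is the largest possible number \cite{DJP}.

\begin{corollary}\label{cor:ae}
Let $\Omega$ be a minimal subshift of one of the following kinds:
\begin{enumerate}
\item a linearly repetitive subshift with infinitely many palindromes, for instance the subshift of any primitive substitution with infinitely many palindromes;
\item a rich subshift satisfying \textup{(L)}.
\end{enumerate}
If the sequence $V(\omega_n)$ is not periodic, then $H_\omega$ has purely singular continuous spectrum for almost every $\omega$, with respect to every invariant probability measure. The same holds for $\Delta_\omega$ if $c(\omega_n)$ is not periodic.
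\end{corollary}

\begin{remark}
The coding of an irrational rotation by two intervals has at most $2n$ words of length $n$ and is rich \cite{BBLV}. Hence the potential
\[
\lambda\,\chi_{[0,\beta)}(\theta+n\alpha \bmod 1)
\]
gives purely singular continuous spectrum for almost every $\theta$, for \emph{all} irrational $\alpha$, all $\beta\in(0,1)$ and all $\lambda\ne0$. Delyon and Petritis \cite{DPet} and Kaminaga \cite{Kam} proved this for almost every $\alpha$. Hetzel and Pavlov \cite{HP} recently found the exact countable set of parameters for which the three-block Gordon argument fails, and asked whether eigenvalues are almost surely absent there as well. The answer is therefore yes.

Corollary~\ref{cor:ae} also covers the natural coding of every interval exchange with the order-reversing permutation that satisfies Keane's condition, since these codings are rich \cite{BMP,BDGZ}.
\end{remark}

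For several classical families we go beyond an almost sure statement. The Thue--Morse subshift is generated by the substitution $\sigma(a)=ab$, $\sigma(b)=ba$.

\begin{theorem}\label{thm:TM}
Let $\omega$ be any element of the Thue--Morse subshift, and let $M$ be reversible. Then no nonzero solution tends to zero as $|n|\to\infty$. Consequently $H_\omega$ has purely singular continuous spectrum whenever $V(a)\neq V(b)$, and so does $\Delta_\omega$ whenever $c(a)\ne c(b)$.
\end{theorem}

Two further families are defined by a sequence of letters $x_0,x_1,\dots$ and a sequence of palindromes $w_n$, with $w_0$ empty. In both cases $\Omega$ consists of the sequences all of whose finite subwords occur in some $w_n$, and $\Omega$ is minimal and aperiodic.
\begin{itemize}
\item For an \emph{Arnoux--Rauzy} subshift, $|\A|\ge2$, every letter occurs infinitely often among the $x_n$, and $w_{n+1}=(w_nx_n)^+$. Here $w^+$ is the shortest palindrome that begins with $w$.
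\item For a \emph{simple Toeplitz} subshift, $(x_n)$ is not eventually constant, and $w_{n+1}=(w_nx_n)^{k_n-1}w_n$ with integers $k_n\ge2$.
\end{itemize}
We call $\omega$ \emph{symmetric} if there is $s\in\Z$ such that $\omega_n=\omega_{s-1-n}$ for all $n$.

\begin{theorem}\label{thm:AR}
Let $\Omega$ be an Arnoux--Rauzy or a simple Toeplitz subshift, let $\omega\in\Omega$ be non-symmetric, and let $M$ be reversible. Then no nonzero solution tends to zero as $|n|\to\infty$. Consequently $H_\omega$, respectively $\Delta_\omega$, has purely singular continuous spectrum if $V(\omega_n)$, respectively $c(\omega_n)$, is not periodic.
\end{theorem}

\begin{remark}
These subshifts satisfy (L), so they have a bounded number of palindromes of each length \cite{ABCD}. Hence their symmetric elements form finitely many orbits. We make no claim about those orbits.

On two letters, Arnoux--Rauzy subshifts are Sturmian, and $H_\omega$ is covered by \cite{DKL}. For larger alphabets, which include the Tribonacci subshift, almost sure results appear in \cite{DZam}. An account of earlier results on simple Toeplitz subshifts is given in \cite{Sell}. This family includes the subshift that describes the Schreier graphs of Grigorchuk's group, for which \cite{GLN} excludes eigenvalues almost surely and on a special orbit.
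\end{remark}

\begin{remark}\label{rem:two}
On a two-letter alphabet, the absence of square summable solutions in all three theorems holds for an \emph{arbitrary} pair of matrices in $SL(2,\C)$; see Appendix~\ref{app}. Thus the two letters may stand for arbitrary finite pieces of a potential, with no symmetry. On the other hand, our method says nothing about subshifts with finitely many palindromes, such as the Rudin--Shapiro subshift.
\end{remark}

\section{Proof of Theorem \ref{thm:ae}}

We place the letter $\omega_n$ between the points $n$ and $n+1$. An integer interval $I=[\alpha,\beta]$ then has length $|I|=\beta-\alpha$ and carries the word $\omega(I)=\omega_\alpha\cdots\omega_{\beta-1}$. We call $I$ \emph{palindromic} if this word is a palindrome. For a word $w=a_1\cdots a_k$ we write $M(w)=M(a_k)\cdots M(a_1)$.

\subsection{Reflected solutions}

Let $R=\operatorname{diag}(1,-1)$. A matrix $X\in SL(2,\C)$ has equal diagonal entries if and only if $RXR=X^{-1}$. So, for reversible $M$,
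\begin{equation}\label{eq:rev}
RM(w)R=M(\tilde w)^{-1},
\end{equation}
where $\tilde w$ is $w$ read backwards. In particular, the matrix of a palindrome has equal diagonal entries.

Let $I=[\alpha,\beta]$ be palindromic, and put $n^*=\alpha+\beta-n$. If $v$ is a solution, then $\tilde v(n)=Rv(n^*)$ satisfies \eqref{eq:cocycle} on $I$. Indeed, for $\alpha\le n<\beta$ we have $\omega_{n^*-1}=\omega_n$, and hence
\[
\tilde v(n+1)=RM(\omega_n)^{-1}v(n^*)=M(\omega_n)\tilde v(n).
\]

A \emph{nest} is a triple $(I,J,d)$, where $I$ is a palindromic interval, $J\subset I$ is an interval with the same center, and $d\ge1$ is an integer such that
\[
J+d\subset I,\qquad \omega(J+d)=\omega(J).
\]
Note that $J-d\subset I$ as well.

\begin{proposition}\label{prop:identity}
Let $(I,J,d)$ be a nest, let $M$ be reversible, and let $y$ be either coordinate of a solution $v$. Then \eqref{eq:main} holds for every $x\in J$.
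\end{proposition}

\begin{proof}
The Wronskian $W=\det(v(n),\tilde v(n))$ is constant on $I$. For $i\le j$ in $I$, the matrix $T=M(\omega([i,j]))$ maps $v(i)$ to $v(j)$ and $\tilde v(i)$ to $\tilde v(j)$. Therefore
\[
v_1(i)\tilde v_1(j)-\tilde v_1(i)v_1(j)=T_{12}W,\qquad
v_2(i)\tilde v_2(j)-\tilde v_2(i)v_2(j)=-T_{21}W.
\]
So for either coordinate, the quantity
\[
F(i,j)=y(i)y(j^*)-y(i^*)y(j)
\]
depends on $i$ and $j$ only through the word $\omega([i,j])$.

Since \eqref{eq:main} is symmetric in $x$ and $x^*$, we may assume $x\le x^*$. Then $[x,x^*]\subset J$, and so $F(x,x^*)=F(x+d,x^*+d)$. Written out, this is
\[
y(x)^2-y(x^*)^2=y(x+d)y(x-d)-y(x^*-d)y(x^*+d). \qedhere
\]
\end{proof}

Write $S(L)=\sum_{|n|\le L}|v(n)|^2$.

\begin{corollary}\label{cor:mass}
Let $(I,J,d)$ be a nest with $I\subset[-L,L]$ and $d>2\ell$. Suppose that $[-\ell,\ell]$ lies in $J$, strictly to the left of its center. Then $S(L)\ge\frac65 S(\ell)$.
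\end{corollary}

\begin{proof}
Applying \eqref{eq:main} to both coordinates, we obtain for $x\in U=[-\ell,\ell]$
\[
|v(x)|^2\le |v(x+d)|\,|v(x-d)|+|v(x^*)|^2+|v(x^*+d)|\,|v(x^*-d)|.
\]
The sets $U\pm d$, $U^*$ and $U^*\pm d$ lie in $I$. All of them, except possibly $U^*-d$, are disjoint from $U$. Put $m=S(\ell)$ and $D=S(L)-S(\ell)$. Summing over $U$ and using the Cauchy--Schwarz inequality gives
\[
m\le 2D+\sqrt{D(m+D)}.
\]
Since $2+\sqrt6<5$, this forces $D\ge m/5$.
\end{proof}

\subsection{Nests at every scale}

\begin{proposition}\label{prop:nests}
Let $\Omega$ be uniformly palindromic, and put $C_1=4(4C)^{2C}$. For every $\omega\in\Omega$ and every integer $r\ge1$, each interval of length $C_1r$ contains a nest $(I,J,d)$ with $|J|\ge r$ and $d\ge r$.
\end{proposition}

\begin{proof}
Put $n=8r$, $k=2C$, and $\ell_i=2n(4C)^{k-i}$ for $1\le i\le k$. The given interval has length $C\ell_1$, so by (P) it contains a palindromic interval $I_1$ with $|I_1|\ge\ell_1$. Once $I_i$ is chosen, let $J_i$ be its central subinterval of length $3r$ or $3r+1$, according to parity. Then $|J_i|\le n/2$. For $i<k$, the part of $I_i$ to the right of $J_i$ has length at least $\ell_i/4=C\ell_{i+1}$. We choose in that part a palindromic interval $I_{i+1}$ with $|I_{i+1}|\ge\ell_{i+1}$.

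Suppose that, for every $i$, the word $u_i=\omega(J_i)$ occurs only once in $\omega(I_i)$. There are $n-|J_i|+1>n/2$ intervals of length $n$ that contain $J_i$. They lie in $I_i$, because $|I_i|\ge2n$. They carry distinct words, because each of these words contains $u_i$ exactly once, and in a different position. The words obtained in this way from $I_j$ with $j>i$ do not contain $u_i$ at all. Altogether we get more than $kn/2=Cn$ distinct words of length $n$, contrary to (L).

Hence, for some $i$, the palindrome $u_i$ also occurs on an interval $J_i+d\subset I_i$ with $d\neq0$. By reflection we may take $d>0$, and then $(I_i,J_i,d)$ is a nest. If $d\ge r$, we are done.

Otherwise let $q=\lceil r/d\rceil$, and let $J$ be obtained from $J_i$ by removing length $r$ at each end. Since $(q-1)d<r$, the intervals $J,J+d,\dots,J+(q-1)d$ lie in $J_i$. It follows that $J+qd\subset J_i+d\subset I_i$ and $\omega(J+qd)=\omega(J)$. So $(I_i,J,qd)$ is the required nest.
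\end{proof}

\subsection{The main proof}

\begin{proof}[Proof of Theorem \ref{thm:ae}]
Put $K=10C_1$. Let $j\ge1$ and $\ell=K^{j-1}$. Call a point $x$ \emph{good at scale $j$} if there is a nest $(I,J,d)$ with $I\subset[x-K^j,x+K^j]$ and $d>2\ell$, such that $[x-\ell,x+\ell]$ lies in $J$ strictly to the left of its center. This notion depends only on $\omega$. By Corollary~\ref{cor:mass},
\begin{equation}\label{eq:step}
S(K^j)\ge\tfrac65\,S(K^{j-1})\quad\text{if $0$ is good at scale $j$.}
\end{equation}

Call the sets $\{iK^j,\dots,(i+1)K^j-1\}$ cells of level $j$. By Proposition~\ref{prop:nests} with $r=10\ell$, the interval $[iK^j,(i+1)K^j]$ contains a nest with $|J|\ge10\ell$ and $d\ge10\ell$. If $\alpha$ is the left endpoint of $J$, then all points of $[\alpha+\ell,\alpha+3\ell]$ are good at scale $j$. So in each cell of level $j$ we can mark one of its $K$ subcells of level $j-1$ that consists of such points.

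Choose $x$ uniformly in $\{0,\dots,K^n-1\}$. For $j=1,\dots,n$, consider the event that $x$ lies in the marked subcell of its cell of level $j$. These $n$ events are independent and have probability $1/K$. By the Chernoff bound, the proportion of points that are good at fewer than $n/(2K)$ of the scales $1,\dots,n$ is at most $e^{-n/(8K)}$. This holds for every $\omega\in\Omega$.

Let $E_n$ be the set of $\omega$ for which $0$ is good at fewer than $n/(2K)$ of these scales. Averaging over the first $K^n$ shifts, we get $\mu(E_n)\le e^{-n/(8K)}$ for every invariant probability measure $\mu$. By the Borel--Cantelli lemma, $\Omega_0=\Omega\setminus\limsup E_n$ has full measure.

Let $\omega\in\Omega_0$ and $K^n\le L<K^{n+1}$, with $n\geq 1$ so large that $\omega\notin E_n$. Then \eqref{eq:step} gives
\[
S(L)\ge(6/5)^{n/(2K)}|v(0)|^2\ge L^\gamma|v(0)|^2,\qquad\text{where }\ \gamma=\frac{\log(6/5)}{4K\log K}.
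\]
A nonzero solution has $v(0)\ne0$, so it is not square summable.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ae}]
There is no absolutely continuous spectrum (Appendix~\ref{app}), so it is enough to check (L) and (P).

(1) Linear repetitivity implies (L). Trimming a long palindrome gives one of length $n$ or $n+1$, and it occurs in every word of length $2Cn$. This is (P). Subshifts of primitive substitutions are linearly repetitive \cite{DHS}.

(2) By (L), in every word of length $(C+1)n$ some word $u$ of length $n$ occurs twice. Let $w$ be the subword spanned by the two occurrences. By richness, $w$ contains one more palindrome than $w$ with its last letter deleted. So $w$ has a palindromic suffix that occurs nowhere else in $w$. This palindrome cannot be a suffix of $u$, so it is longer than $n$.
\end{proof}

\section{Proofs of Theorems \ref{thm:TM} and \ref{thm:AR}}

In this section $M$ is reversible, and $v$ is a nonzero solution that tends to zero as $|n|\to\infty$. In each case we derive a contradiction. The spectral statements then follow from Appendix~\ref{app}.

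\subsection{A decaying solution inside a palindrome}

Let $\Sol$ be the two-dimensional space of solutions. Let $I=[\alpha,\beta]$ be a palindromic interval that contains $0$, and let $s=\alpha+\beta$ be the mirror image of $0$. For $f\in\Sol$, let $\rho_If$ be the solution that equals $Rf(s-n)$ for $n\in I$. Then $\rho_I$ is a linear involution of $\Sol$.

If $\omega(I+d)=\omega(I)$, let $G_df$ be the solution that equals $f(n+d)$ for $n\in I$. When $\Sol$ is identified with $\C^2$ by evaluation at $\alpha$, the map $G_d$ becomes the transfer matrix from $\alpha$ to $\alpha+d$. In particular, $\det G_d=1$.

We call $d\ne0$ a \emph{return} of $I$ if the smallest interval $I'$ containing $I$ and $I+d$ is palindromic. The reflection of $I'$ is $n\mapsto s+d-n$. So for a return we have $\omega(I+d)=\omega(I)$ and $G_d=\rho_I\rho_{I'}$, whence
\begin{equation}\label{eq:dihedral}
\rho_IG_d\,\rho_I=G_d^{-1}.
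\end{equation}

\begin{proposition}\label{prop:traces}
Let $\Omega$ be minimal and aperiodic, and let $\omega\in\Omega$ be non-symmetric. Let $I$ run through a sequence of palindromic intervals containing $0$, with $|I|\to\infty$. The shifts $d,d'$ below may depend on $I$.
\begin{enumerate}
\item We have $|s|\to\infty$. If $d$ is a return, then $|d|\to\infty$ and $|s+d|\to\infty$.
\item Eventually $v$ and $\rho_Iv$ form a basis of $\Sol$. If $\omega(I+d)=\omega(I)$, $|d|\to\infty$ and $|s+d|\to\infty$, then both coordinates of $G_dv$ in this basis tend to zero.
\item If $d$ and $d'$ are returns, then $|\tr G_d|\to\infty$ and
\begin{equation}\label{eq:product}
\tr(G_dG_{d'})=(1+o(1))\,\tr G_d\,\tr G_{d'}.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
(1) If $s$ or $s+d$ were constant along a subsequence, $\omega$ would have arbitrarily long palindromes with a common center, and would be symmetric. If $d$ were constant along a subsequence, $\Omega$ would have arbitrarily long words of period $|d|$, and hence a periodic point.

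(2) For $g=\xi v+\eta\,\rho_Iv$ we have $g(0)=\xi v(0)+\eta Rv(s)$ and $Rg(s)=\xi Rv(s)+\eta v(0)$. Therefore
\[
|g(0)|+|g(s)|\ge(|\xi|+|\eta|)\,(|v(0)|-|v(s)|).
\]
Since $v(0)\ne0$ and $v(s)\to0$, the two solutions are eventually independent. For $g=G_dv$, the left side equals $|v(d)|+|v(s+d)|$, which tends to zero.

(3) The map $\rho_I$ exchanges the two basis vectors. By \eqref{eq:dihedral}, the off-diagonal entries of $G_d$ in this basis are opposite. By (1) and (2), its first column tends to zero. So
\[
G_d=\begin{pmatrix}\varepsilon&-\delta\\ \delta&t-\varepsilon\end{pmatrix},\qquad t=\tr G_d,\qquad \varepsilon,\delta\to0.
\]
The equation $\varepsilon(t-\varepsilon)+\delta^2=1$ forces $|t|\to\infty$. Multiplying two matrices of this form gives \eqref{eq:product}.
\end{proof}

\subsection{The Thue--Morse subshift}

We use three standard facts. Every element of $\Omega$ is a shift of $\sigma(\omega')$ for some $\omega'\in\Omega$. No word of $\Omega$ has the form $xwxwx$ with $x$ a letter; in particular there are no cubes. For even $n$, the words $\sigma^n(a)$ and $\sigma^n(b)$ are palindromes.

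Put $A_n=M(\sigma^n(a))$ and $B_n=M(\sigma^n(b))$. Then $A_{n+1}=B_nA_n$ and $B_{n+1}=A_nB_n$, so $\tr A_n=\tr B_n$ for $n\ge1$.

\begin{proof}[Proof of Theorem \ref{thm:TM} for non-symmetric $\omega$]
Let $n\ge2$ be even and $N=2^n$. Partition $\omega$ into blocks $\sigma^n(a)$ and $\sigma^n(b)$, called $a$-blocks and $b$-blocks, so that the sequence of blocks is again an element of $\Omega$. Let $I$ be a block that contains $0$. Passing to a subsequence and renaming the letters, we may assume that $I$ is an $a$-block. Let $k$ and $l$ be the numbers of $b$-blocks between $I$ and the nearest $a$-block on the left and on the right. Then $k,l\in\{0,1,2\}$, and we may assume that they do not depend on $n$.

The shifts $d=-(k+1)N$ and $d'=(l+1)N$ are returns of $I$, with $G_d=(B_n^kA_n)^{-1}$ and $G_{d'}=B_n^lA_n$. Put $t=\tr A_n$ and $\tau_j=\tr(B_n^jA_n)$. By the Cayley--Hamilton theorem,
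\[
\tau_0=t,\qquad \tau_2=t(\tau_1-1).
\]
Proposition~\ref{prop:traces} gives
\[
|\tau_k|,\,|\tau_l|\to\infty,\qquad \tr B_n^{\,l-k}=(1+o(1))\,\tau_k\tau_l.
\]
If $k=l$, the left side of the last equation is $2$, which is impossible. If $|k-l|=1$, the left side is $t$. In this case $|\tau_1|\to\infty$, and $\tau_k\tau_l$ is nonzero and equals $t\tau_1$ or $t\tau_1(\tau_1-1)$. This is again impossible. Hence $\{k,l\}=\{0,2\}$.

The sequence of blocks is a concatenation of groups $abba$ and $baab$, with no three consecutive groups equal. Consider the group that contains $I$, and the adjacent group closer to $I$. If they were different, $k$ or $l$ would be $1$. So they are equal, and together with their two neighbors they read
\[
baab\ abb\underline{a}\ \underline{a}bba\ baab
\qquad\text{or}\qquad
abba\ ba\underline{a}b\ b\underline{a}ab\ abba,
\]
where $I$ is one of the underlined blocks. In both cases the sixteen blocks form a palindromic interval $\hat I$. Let $J$ be the interval between the centers of the underlined blocks.

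Number the blocks from $0$ to $15$. In the first case, shifting the underlined pair $(7,8)$ by six places gives $(1,2)$ and $(13,14)$, which both read $aa$. In the second case, shifting the range $6,\dots,9$ gives $0,\dots,3$ and $12,\dots,15$, which both read $abba$. Thus $(\hat I,J,6N)$ is a nest. If $x$ is the center of $I$, then the other five points in \eqref{eq:main} for this nest are centers of $a$-blocks $I+jN$ with $j\ne0$.

Proposition~\ref{prop:traces}(2) applies to each of these shifts $jN$. Indeed, if $|j|=1$ the shift is a return, and if $|j|\ge2$ then $|s+jN|\ge N$. Let $y$ be the first coordinate of $v$. At the point $x$, both $v$ and $\rho_Iv$ have first coordinate $y(x)$. Since they span $\Sol$, we have $y(x)\neq0$. Evaluating $G_{jN}v$ at $x$, we find $y(x+jN)=o(1)\,y(x)$. Now \eqref{eq:main} gives $y(x)^2=o(1)\,y(x)^2$, a contradiction.
\end{proof}

For $H_\omega$, the absence of eigenvalues in the symmetric case is known \cite{DPey,DGR,LQY}. We give a short proof for general $M$, in the spirit of \cite{DPey}.

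\begin{proof}[Proof of Theorem \ref{thm:TM} for symmetric $\omega$]
The words $aa$ and $bb$ occur only across a boundary between blocks $ab$, $ba$. So $aabaa$ and $bbabb$ are not words of $\Omega$. The other palindromes of length five contain a word $xwxwx$. Hence no element of $\Omega$ is symmetric about a letter, and after a shift $\omega_n=\omega_{-1-n}$ for all $n$.

Since $\omega_{-1}=\omega_0$, we have $\omega=\sigma(\omega')$ with a block boundary at $0$. The sequence $\omega'$ is invariant under reflection about $0$ combined with the exchange of letters. This operation fixes both words $ab$ and $ba$. So if we write $\omega'$ as a shift of $\sigma(\omega'')$, then $\omega''$ is symmetric. As it cannot be symmetric about a letter, $0$ is again a block boundary. By iteration, after renaming the letters, $\omega([0,2^n])=\sigma^n(a)$ for all $n$.

The sequences $v(n)\pm Rv(-n)$ are decaying solutions, and at least one is nonzero. So we may assume that $v(0)$ is a standard basis vector $e$. Then $A_ne\to0$.

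For even $n$, relation \eqref{eq:rev} allows us to write
\[
A_{n+1}=\begin{pmatrix}X&\beta_n\\ \gamma_n&Y\end{pmatrix},\qquad
B_{n+1}=\begin{pmatrix}Y&\beta_n\\ \gamma_n&X\end{pmatrix}.
\]
With $h=XY+\beta_n\gamma_n=1+2\beta_n\gamma_n$, multiplication gives
\[
A_{n+2}=\begin{pmatrix}h&2Y\beta_n\\ 2X\gamma_n&h\end{pmatrix},\qquad
B_{n+2}=\begin{pmatrix}h&2X\beta_n\\ 2Y\gamma_n&h\end{pmatrix},
\]
and then $(\beta_{n+2},\gamma_{n+2})=2h(X+Y)\,(\beta_n,\gamma_n)$. Since $A_{n+2}e\to0$, we have $h\to0$, so $\beta_n\gamma_n\to-\frac12$. The ratio $\beta_n/\gamma_n$ is thus eventually a nonzero constant, and neither $\beta_n$ nor $\gamma_n$ tends to zero. But one of them is a coordinate of $A_{n+1}e$, a contradiction.
\end{proof}

\subsection{Simple Toeplitz and Arnoux--Rauzy subshifts}

Put $X_n=M(w_n)$.

\begin{proof}[Proof of Theorem \ref{thm:AR} for simple Toeplitz subshifts]
For every $n$, the sequence $\omega$ consists of copies of $w_n$ separated by single letters. So $0$ lies in an interval $I$ that carries the middle copy in a word $w_n\,x\,w_n\,x'\,w_n$, where $x$ and $x'$ are letters. The shifts $\mp(|w_n|+1)$ are returns, with matrices $(M(x)X_n)^{-1}$ and $M(x')X_n$. The trace of their product is $\tr(M(x)^{-1}M(x'))$, which is bounded. This contradicts Proposition~\ref{prop:traces}(3).
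\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:AR} for Arnoux--Rauzy subshifts]
Let $n$ be so large that every letter occurs among $x_0,\dots,x_{n-1}$. For $x\in\A$, let $j(n,x)$ be the largest $j<n$ with $x_j=x$. Note that $j(n,x)\to\infty$ as $n\to\infty$. We use the following known description of return words \cite{DJP,JV}: the word spanned by two consecutive occurrences of $w_n$ is
\begin{equation}\label{eq:return}
(w_nx)^+=w_n\,w_{j(n,x)}^{-1}\,w_n
\end{equation}
for some letter $x$, and the equality \eqref{eq:return} holds for every letter $x$. In words, the two occurrences overlap along $w_{j(n,x)}$. In particular, the occurrences of $w_n$ cover $\Z$.

Put $\tau(m,k)=\tr(X_k^{-1}X_m)$, which is symmetric in $m$ and $k$. Let $I$ be an occurrence of $w_n$ that contains $0$. The shifts to the preceding and the following occurrence are returns. Their matrices are $(X_i^{-1}X_n)^{-1}$ and $X_j^{-1}X_n$, where $i,j<n$ and $i,j\to\infty$. By Proposition~\ref{prop:traces},
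\begin{equation}\label{eq:AR1}
|\tau(n,i)|,\,|\tau(n,j)|\to\infty,\qquad \tau(i,j)=(1+o(1))\,\tau(n,i)\,\tau(n,j).
\end{equation}
In particular $i\ne j$ for large $n$.

Next, put $n'=j(n,x_n)$ and $t_n=\tau(n,n')$. By \eqref{eq:return} and the Cayley--Hamilton theorem,
\begin{equation}\label{eq:AR2}
X_{n+1}=X_nX_{n'}^{-1}X_n=t_nX_n-X_{n'},\qquad \tau(n+1,n)=t_n.
\end{equation}
The point $0$ lies in an occurrence of $w_{n+1}$, which is the union of two occurrences of $w_n$. One of them contains $0$, and the shift to the other is a return with trace $t_n$. Hence $|t_n|\to\infty$, again by Proposition~\ref{prop:traces}. We show that this is incompatible with \eqref{eq:AR1}.

Let $h_n$ be the diagonal entry of $X_n$. By \eqref{eq:AR2}, any entry of $X_n$ that stays bounded must tend to zero. If both off-diagonal entries were bounded, so would be $h_n$, and then $X_n\to0$, contrary to $\det X_n=1$. So one off-diagonal entry, say $\beta_n$, is unbounded. Choose $n_0$ such that $|t_n|\ge3$ for $n\ge n_0$, and $|\beta_{n_0}|>|\beta_k|$ for all $k<n_0$. By \eqref{eq:AR2} and induction, for all $n\ge n_0$,
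\begin{equation}\label{eq:AR3}
|\beta_n|>|\beta_k|\ \text{ for } k<n,\qquad |\beta_{n+1}|\ge(|t_n|-1)\,|\beta_n|.
\end{equation}

The other off-diagonal entry is $(h_n^2-1)/\beta_n$. With $\theta_n=h_n/\beta_n$, we obtain for $m,k\ge n_0$
\begin{equation}\label{eq:AR4}
\tau(m,k)=\frac{\beta_m}{\beta_k}+\frac{\beta_k}{\beta_m}-\beta_m\beta_k(\theta_m-\theta_k)^2.
\end{equation}
On the other hand, $\tau(n+1,n)=(\beta_{n+1}+\beta_{n'})/\beta_n$ by \eqref{eq:AR2}. Comparing the two expressions gives
\[
|\beta_{n+1}\beta_n|\,|\theta_{n+1}-\theta_n|^2=\Big|\frac{\beta_n}{\beta_{n+1}}-\frac{\beta_{n'}}{\beta_n}\Big|\le2.
\]
By \eqref{eq:AR3}, $|\theta_{n+1}-\theta_n|=o(1/|\beta_n|)$. Since $|\beta_n|$ grows at least geometrically, summation gives $|\theta_m-\theta_k|=o(1/|\beta_k|)$ as $k\to\infty$, uniformly in $m>k$. So \eqref{eq:AR4} becomes
\[
\tau(m,k)=(1+o(1))\,\beta_m/\beta_k\qquad(m>k\to\infty).
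\]
In \eqref{eq:AR1} we may assume $j<i<n$. Then $|\tau(i,j)|\le(1+o(1))\,|\tau(n,j)|$, which contradicts \eqref{eq:AR1}.
\end{proof}

\appendix

\section{From the operators to reversible matrices}\label{app}

Suppose that $H_\omega u=zu$. Put $v(n)=\big(u(n)+u(n-1),\ u(n)-u(n-1)\big)$. Then \eqref{eq:cocycle} holds with
\[
M(a)=\begin{pmatrix}h&h+1\\ h-1&h\end{pmatrix},\qquad h=\frac{z-V(a)}2.
\]
Next, consider an equation of the form
\[
c(\omega_n)f(n+1)+c(\omega_{n-1})f(n-1)=\big(h(\omega_n)+h(\omega_{n-1})\big)f(n),
\]
with $c$ nowhere zero. The choice $h=(1-z)c$ gives $\Delta_\omega f=zf$. Other choices give Jacobi operators, among them those of \cite{GLN}. Put
\[
g(n)=c(\omega_n)f(n+1)-h(\omega_n)f(n)=h(\omega_{n-1})f(n)-c(\omega_{n-1})f(n-1).
\]
Then $v(n)=(f(n),g(n))$ satisfies \eqref{eq:cocycle} with
\[
M(a)=\frac1{c(a)}\begin{pmatrix}h(a)&1\\ h(a)^2-c(a)^2&h(a)\end{pmatrix}.
\]
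In both cases $M$ is reversible, and $v$ is nonzero and square summable if the eigenfunction is.

For the absolutely continuous spectrum we use the following theorem: a Jacobi matrix whose coefficients take finitely many values, are nonzero off the diagonal, and are not eventually periodic in either direction, has no absolutely continuous spectrum (\cite{Rem}; see also \cite{Kot,BP}). Over a minimal subshift, eventually periodic coefficients are periodic, so the theorem applies to $H_\omega$ when $V(\omega_n)$ is not periodic.

The operator $\Delta_\omega$ is unitarily equivalent to a Jacobi matrix whose squared off-diagonal entries are $p_n(1-p_{n+1})$, where $p_n=c(\omega_n)/(c(\omega_{n-1})+c(\omega_n))$. If these entries are periodic, then $p_n$ obeys a periodic invertible recursion and takes finitely many values, so it is periodic. Then $c(\omega_n)/c(\omega_{n-1})$ is periodic, and so is the finitely valued positive sequence $c(\omega_n)$. Hence the theorem applies to $\Delta_\omega$ when $c(\omega_n)$ is not periodic.

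Finally we justify Remark~\ref{rem:two}, using a classical property of pairs $A,B\in SL(2,\C)$. The matrix $Z=AB-BA$ satisfies $\tr Z=\tr ZA=\tr ZB=0$. If $\det Z\ne0$, then $(ZA)^2=(ZB)^2=Z^2$, so conjugation by $Z$ inverts both $A$ and $B$. A scalar multiple of $Z$ is conjugate to $R$, so the pair is reversible in a suitable basis.

If $\det Z=0$, then $A$ and $B$ have a common eigenvector, and we may take them upper triangular. A nonzero square summable solution $v$ then gives one for their diagonal parts, namely $(0,v_2)$ if $v_2\not\equiv0$, and $v$ itself otherwise. The diagonal parts are inverted by the exchange of coordinates, which is conjugate to $R$. So this case also reduces to a reversible pair.

\end{document}
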